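\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\bM}{\partial M}
\newcommand{\dn}{\partial_n}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}{\noindent{\sc Proof}}{\rule{2mm}{2mm}\medskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{df}[lem]{Definition}

\title{\bf Constant $Q$-curvature metrics without integral pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent=0pt
\parskip=4pt
\maketitle

\begin{center}{\bf Abstract}\end{center}
We prove that every compact four-dimensional Riemannian manifold with non-negative Yamabe invariant, closed or with umbilic boundary, carries a conformal metric with constant $Q$-curvature, zero $T$-curvature and totally geodesic boundary. No pinching condition and no hypothesis on the Paneitz operator are needed. More precisely, we give a necessary and sufficient condition for the existence of such a metric whenever the total $(Q,T)$-curvature lies below its spherical value, and we show that a non-negative Yamabe invariant implies this condition. Moreover, we prove that the Paneitz operator of a locally conformally flat manifold with positive Yamabe invariant is always non-negative with trivial kernel. As a consequence, on such a manifold the metric is unique up to scaling when the Euler characteristic is non-positive. Examples show that the existence theorem fails for negative Yamabe invariant, and that the spectral theorem fails without conformal flatness.

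\bigskip
\centerline{\bf AMS subject classification: 53C18, 53C21, 35J40, 58J50}

\section{Introduction}

The four-dimensional counterpart of the uniformization problem asks for a metric of constant $Q$-curvature in a given conformal class. Unlike the Laplacian of a surface, the operator which governs this problem need not be positive and may have non-constant functions in its kernel. Integral pinching conditions on the curvature have been the main tool for excluding these phenomena.

We begin with the objects involved. All manifolds are smooth, compact and connected, and the boundary may be empty. With $\D={\rm div}\,\n$, the Paneitz operator and the $Q$-curvature of a four--manifold $(M,g)$ are
$$
P^4_gu=\D^2u-{\rm div}\Big(\big(\tfrac23Rg-2Ric\big)\n u\Big),\qquad Q_g=-\tfrac1{12}\big(\D R-R^2+3|Ric|^2\big).
$$
An umbilic boundary becomes totally geodesic after a conformal change, and we always work with such representatives. Let $\dn$ be the inward normal derivative. On functions with $\dn u=0$, the boundary operator and the boundary curvature of Chang and Qing \cite{cq} then reduce to
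$$
P^3_gu=\tfrac12\dn\D u,\qquad T_g=-\tfrac1{12}\dn R .
$$
On $\cH=\{u\in H^2(M):\dn u=0\}$ we consider the forms
$$
\cP(u,v)=\int_M\Big(\D u\D v+\tfrac23R\langle\n u,\n v\rangle-2Ric(\n u,\n v)\Big)dV,\qquad
\ell(v)=\int_MQv\,dV+\oint_{\bM}Tv\,dS .
$$
The operator associated with $\cP$ is denoted by $P^{4,3}_g$; on a closed manifold it is $P^4_g$. Its kernel $\cN$ contains the constants, and is called trivial if it contains nothing else. The space $\cN$, the restriction of $\ell$ to $\cN$, and the total curvature $\kappa=\ell(1)$ are conformally invariant. We write $Y$ for the Yamabe invariant of $(M,\bM,[g])$. Finally, we set $\kappa_*=8\pi^2$ if $M$ is closed and $\kappa_*=4\pi^2$ otherwise. These are the values of $\kappa$ for the sphere and the hemisphere.

Chang and Yang \cite{cy} solved the problem on closed manifolds when $\kappa<8\pi^2$ and $P^4_g$ is non-negative with trivial kernel. Gursky \cite{gu} found a geometric condition under which their theorem applies.

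\begin{thm}({\bf Chang-Yang, Gursky})\\
Let $(M,g)$ be a closed four--manifold with $Y\geq0$ and $\kappa\geq0$. Then $P^4_g$ is non-negative with trivial kernel, and $[g]$ contains a metric of constant $Q$-curvature.
\end{thm}

Gursky and Viaclovsky \cite{gv} allowed $\kappa$ to be negative, subject to a pinching condition. Catino and Ndiaye \cite{cn} carried this over to manifolds with boundary.

\begin{thm}\label{t:cn}({\bf Gursky-Viaclovsky, Catino-Ndiaye})\\
Let $(M,g)$ be a compact four--manifold with umbilic boundary. If $Y>0$ and $\kappa+\frac16Y^2>0$, then $P^{4,3}_g$ is non-negative with trivial kernel, and $[g]$ contains a metric with constant $Q$-curvature, constant $T$-curvature and zero mean curvature.
\end{thm}

In another direction, Djadli and Malchiodi \cite{dm}, and Ndiaye \cite{nd} in the case with boundary, used min-max methods to allow negative eigenvalues.

\begin{thm}\label{t:dm}({\bf Djadli-Malchiodi, Ndiaye})\\
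If $P^{4,3}_g$ has trivial kernel and $\kappa$ is not a positive integer multiple of $\kappa_*$, then $[g]$ contains a metric with constant $Q$-curvature, zero $T$-curvature and zero mean curvature.
\end{thm}

The hypothesis on the kernel is not just technical. Gover \cite{go} observed that a non-trivial kernel obstructs the prescription of $Q$-curvature. Fardoun and Regbaoui \cite{fr} obtained existence for $\kappa<0$ under a condition on the nodal domains of the functions in the kernel.

The purpose of this paper is to determine what remains of Theorem \ref{t:cn} when the pinching condition is removed. For the existence of the metric, the sign of the scalar curvature is enough.

\begin{thm}\label{t:main}
Let $(M,g)$ be a compact four--manifold, closed or with umbilic boundary. If $Y\geq0$, then $[g]$ contains a metric with constant $Q$-curvature, zero $T$-curvature and totally geodesic boundary.
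\end{thm}

This rests on a complete solution of the problem below the spherical value of $\kappa$.

\begin{df}
The class $[g]$ is {\em balanced} if every non-constant $w\in\cN$ satisfies
$$
\min_Mw<\frac{\ell(w)}{\kappa}<\max_Mw\quad\mbox{when }\kappa\neq0,\qquad\qquad\ell(w)=0\quad\mbox{when }\kappa=0 .
$$
\end{df}

\begin{thm}\label{t:crit}
Let $(M,g)$ be a compact four--manifold, closed or with umbilic boundary, and assume $\kappa<\kappa_*$. Then $[g]$ contains a metric with constant $Q$-curvature, zero $T$-curvature and totally geodesic boundary if and only if it is balanced.
\end{thm}

We turn to the spectral part of Theorem \ref{t:cn}. On a locally conformally flat manifold $\kappa=4\pi^2\chi(M)$, so the pinching condition bounds the Euler characteristic from below. Eastwood and Singer \cite{es} constructed particular metrics on the connected sums $k(S^1\times S^3)$, for every $k$, whose Paneitz operator is non-negative with trivial kernel. We show that this holds for all conformally flat structures of positive type.

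\begin{thm}\label{t:lcf}
Let $(M,g)$ be a compact locally conformally flat four--manifold, closed or with umbilic boundary. If $Y>0$, then $P^{4,3}_g$ is non-negative with trivial kernel. If moreover $\chi(M)\leq0$, the metric of Theorem \ref{t:main} is unique up to scaling.
\end{thm}

The strict inequality $Y>0$ is needed here. The product of the unit two-sphere with a hyperbolic surface is conformally flat and scalar-flat, and the first spherical harmonics lie in the kernel of its Paneitz operator. Our last result shows that the other hypotheses cannot be dropped either.

\begin{thm}\label{t:ex}
{\em (i)} The sphere $S^4$ and the hemisphere $S^4_+$ carry metrics with totally geodesic boundary and $Y>0$ for which $P^{4,3}_g$ has a negative eigenvalue, and others for which it has non-trivial kernel.

{\em (ii)} A product of two closed surfaces of genus two carries a conformal class with $Y<0$ and $\kappa<0$ which contains no metric of constant $Q$-curvature.
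\end{thm}

Let us state the scope of these results. When the kernel is trivial, Theorems \ref{t:main} and \ref{t:crit} follow from Theorem \ref{t:dm} and Lemma \ref{l:rigid} below. The new cases are those with non-trivial kernel, and Theorem \ref{t:ex} shows that they occur with both possible outcomes. We do not treat non-trivial kernels when $\kappa\geq\kappa_*$, and we do not improve the sphere theorems of \cite{cn}.

Theorem \ref{t:crit} is proved by a saddle point argument, in which the kernel is grouped with the positive or with the negative eigenspaces according to the sign of $\kappa$. To show that $Y\geq0$ implies the balancing condition, we blow up the metric at a maximum point of a function in the kernel. The idea of computing $Q$ in such a blow-up is due to Hang and Yang \cite{hy}. For Theorem \ref{t:lcf} we place the inverse of the Paneitz operator at the end of a family of conformally covariant operators on one-forms, which starts from the identity and never acquires a kernel. Families of fractional order were used for functions by Qing and Raske \cite{qr} and by Guillarmou and Qing \cite{gq}.

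Section 2 collects the notation and some known facts. Theorems \ref{t:crit} and \ref{t:main} are proved in Sections 3 and 4, Theorem \ref{t:lcf} in Section 5, and Theorem \ref{t:ex} in Section 6.

\section{Preliminaries and notations}

From now on $\bM$ is totally geodesic or empty. The conformal metrics with the same property are the metrics $g_u=e^{2u}g$ with $u\in\cH$ smooth. By the Codazzi equation, $Ric(n,X)=0$ for $X$ tangent to $\bM$. Hence, for smooth $u\in\cH$ and any $v\in\cH$,
$$
\cP(u,v)=\int_MvP^4u\,dV+2\oint_{\bM}vP^3u\,dS .
$$
The transformation laws are \cite{cq,nd}
$$
P^4_{g_u}=e^{-4u}P^4_g,\quad P^3_{g_u}=e^{-3u}P^3_g,\quad P^4_gu+2Q_g=2Q_{g_u}e^{4u},\quad P^3_gu+T_g=T_{g_u}e^{3u}.
$$
They give
\begin{equation}\label{law}
\cP_{g_u}=\cP_g,\qquad\ell_{g_u}=\ell_g+\tfrac12\cP_g(u,\cdot).
\end{equation}

By interpolation, for every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{gard}
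\int_M(\D u)^2dV\leq(1+\e)\cP(u,u)+C_\e\int_Mu^2dV,\qquad u\in\cH .
\end{equation}
Thus $\cP$ has discrete spectrum with respect to any smooth positive measure, its eigenvalues tend to $+\infty$, and the Fredholm alternative holds. The boundary value problem $(\D^2,\dn,\dn\D)$ is elliptic. Therefore the eigenfunctions are smooth, as are the weak solutions of the equations considered below (see \cite{cy,nd}).

We shall use the following expression for $\ell$, where $E$ is the trace-free Ricci tensor.

\begin{lem}\label{l:ell}
For every $v\in\cH$,
$$
\ell(v)=\int_M\Big(-\tfrac1{12}R\D v+\tfrac1{48}R^2v-\tfrac14|E|^2v\Big)dV .
$$
\end{lem}
\begin{pf}
We have $Q=-\frac1{12}\D R+\frac1{48}R^2-\frac14|E|^2$. Since $\dn v=0$, Green's formula gives $\int v\D R=\int R\D v-\oint v\,\dn R$. The resulting boundary term cancels $\oint Tv$.
\end{pf}

The sign of $Y$ is the sign of the first Neumann eigenvalue of $L=-6\D+R$. If $Y>0$, the Neumann Green's function of $L$ satisfies the standard bounds
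\begin{equation}\label{green}
C^{-1}d(x,y)^{-2}\leq G(x,y)\leq Cd(x,y)^{-2},\qquad|\n_xG(x,y)|\leq Cd(x,y)^{-3}.
\end{equation}

Next we recall three known results. The first is the Moser-Trudinger-Adams inequality. The closed case is in \cite{fo,cy}. The case with boundary follows by even reflection, which halves the constant; see also \cite{nd}.

\begin{pro}\label{p:mt}
For every $\alpha\in(0,\kappa_*)$ there is $C$ such that
$$
\log\int_Me^{4u}dV\leq\frac1\alpha\int_M(\D u)^2dV+C\|u\|_{L^1}+C,\qquad u\in\cH .
$$
Moreover, the map $u\mapsto e^{4u}$ sends weakly convergent sequences in $\cH$ to strongly convergent sequences in $L^2$.
\end{pro}

The second is \cite[Theorem B]{gu} for closed manifolds and \cite[Lemma 5.2]{cn} otherwise.

\begin{lem}\label{l:rigid}
If $Y\geq0$, then $\kappa\leq\kappa_*$. Equality holds only if $(M,g)$ is conformal to the round sphere or hemisphere.
\end{lem}

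The third is Rabinowitz's saddle point theorem \cite[Theorem 4.6]{ra}. When $V=0$ it is the usual minimization principle.

\begin{pro}\label{p:saddle}
Let $J$ be a $C^1$ functional on a Hilbert space $V\oplus X$, with $\dim V<\infty$, which satisfies the Palais-Smale condition. If $J$ is bounded below on $X$ and $J(u)\to-\infty$ as $u\to\infty$ in $V$, then $J$ has a critical point.
\end{pro}

\section{Balanced conformal classes}

In this section we prove Theorem \ref{t:crit}. The existence part is the case $f=1$ of the following statement.

\begin{thm}\label{t:presc}
Assume that $[g]$ is balanced and $\kappa<\kappa_*$. For every smooth positive function $f$ there is a smooth $u\in\cH$ such that $T_{g_u}=0$ and
$$
Q_{g_u}=\frac{\kappa f}{\int_Mfe^{4u}dV}.
$$
\end{thm}

If $\kappa=0$, then $\ell$ vanishes on $\cN$. The equation $\frac12\cP(u,\cdot)+\ell=0$ is therefore solvable, and (\ref{law}) gives the result. So we assume $\kappa\neq0$, and we first choose a good background metric.

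\begin{lem}\label{l:back}
After a conformal change, $\ell(v)=\kappa\int v\,d\mu$ for all $v\in\cH$, where $\mu$ is a smooth positive probability measure.
\end{lem}
\begin{pf}
The function
$$
\Phi(w)=\log\int_Me^wdV-\frac{\ell(w)}\kappa
$$
is well defined and convex on the finite-dimensional space $\cN/\R$. For non-constant $w$,
$$
\lim_{t\to+\infty}\frac{\Phi(tw)}t=\max w-\frac{\ell(w)}\kappa>0 .
$$
Hence $\Phi$ has a minimum point $w_0$. Let $\mu$ be the probability measure proportional to $e^{w_0}dV$. The equation $\Phi'(w_0)=0$ says that $\kappa\mu-\ell$ vanishes on $\cN$. Thus $\frac12\cP(u,\cdot)+\ell=\kappa\mu$ has a smooth solution $u$, and we replace $g$ by $g_u$.
\end{pf}

Let $\cH_0=\{u\in\cH:\int u\,d\mu=0\}$. On this space we set
$$
F(u)=\log\int_Mfe^{4u}dV,\qquad d\mu_u=e^{-F(u)}fe^{4u}dV,\qquad J(u)=\cP(u,u)-\kappa F(u).
$$
Each $\mu_u$ is a probability measure, and
\begin{equation}\label{dJ}
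J'(u)v=2\cP(u,v)-4\kappa\int_Mv\,d\mu_u,\qquad v\in\cH_0 .
\end{equation}
At a critical point we have $\frac12\cP(u,\cdot)+\kappa\mu=\kappa\mu_u$ on $\cH_0$. This identity also holds on the constants, hence on all of $\cH$. By (\ref{law}) it means $\ell_{g_u}=\kappa\mu_u$, which is the conclusion of Theorem \ref{t:presc}.

Diagonalizing $\cP$ in $L^2(\mu)$, we write
$$
\cH_0=V_-\oplus V_0\oplus V_+,\qquad u=u^-+u^0+u^+,
$$
according to the sign of the eigenvalues. The spaces $V_-$ and $V_0$ are finite-dimensional. On $V_+$ the form $\cP$ is equivalent to the square of the $H^2$ norm, which we denote by $\|\cdot\|$.

\begin{lem}[Bounds on $F$]\label{l:F}
There are $c,C>0$ such that
\begin{equation}\label{low}
F(u)\geq c\big(\|u^-\|+\|u^0\|\big)-C,\qquad u\in\cH_0 .
\end{equation}
For every $\alpha\in(0,\kappa_*)$ there is $C_\alpha$ such that
\begin{equation}\label{up}
F(u)\leq\frac1\alpha\cP(u,u)+C_\alpha,\qquad u\in V_+ .
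\end{equation}
\end{lem}
\begin{pf}
Since $u$ has mean zero, $\int\max(u,0)\,d\mu=\frac12\|u\|_{L^1(\mu)}$. By Jensen's inequality, $\int e^{4u}d\mu\geq1$, and so
$$
2\int_Me^{4u}d\mu\geq\int_M(e^{4u}+1)\,d\mu\geq\int_Me^{4\max(u,0)}d\mu\geq e^{2\|u\|_{L^1(\mu)}} .
$$
The projections onto $V_-$ and $V_0$ are given by integration against smooth functions, so they are bounded on $L^1$. This proves (\ref{low}).

For (\ref{up}), choose $\alpha'\in(\alpha,\kappa_*)$ and $\e>0$ with $(1+2\e)/\alpha'<1/\alpha$. Split $u=u'+u''$, where $u'$ lies in the span of finitely many eigenfunctions and $u''$ in the span of the others. If we take enough eigenfunctions, (\ref{gard}) gives $\int(\D u'')^2\leq(1+2\e)\cP(u'',u'')$. By Proposition \ref{p:mt},
$$
F(u)\leq4\|u'\|_{L^\infty}+F(u'')\leq\frac{1+2\e}{\alpha'}\cP(u'',u'')+C\,\cP(u,u)^{1/2}+C ,
$$
and (\ref{up}) follows.
\end{pf}

\begin{pro}[Compactness]\label{p:ps}
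The functional $J$ satisfies the Palais-Smale condition.
\end{pro}
\begin{pf}
Let $J(u_j)$ be bounded and $\e_j=\|J'(u_j)\|\to0$. Taking $v=u_j^-$ in (\ref{dJ}), we get
$$
2|\cP(u_j^-,u_j^-)|\leq4|\kappa|\,\|u_j^-\|_{L^\infty}+\e_j\|u_j^-\| .
$$
So $u_j^-$ is bounded, and therefore
\begin{equation}\label{en}
\cP(u_j^+,u_j^+)-\kappa F(u_j)\leq C .
\end{equation}
If $\kappa<0$, then (\ref{en}) and (\ref{low}) show at once that $u_j^+$ and $u_j^0$ are bounded.

Suppose $0<\kappa<\kappa_*$, and fix $\alpha\in(\kappa,\kappa_*)$. Taking $v=u_j^0$ in (\ref{dJ}), we get $|\int u_j^0\,d\mu_{u_j}|\leq C\e_j\|u_j^0\|$. By Jensen's inequality,
$$
F(u_j^++u_j^-)=F(u_j)+\log\int_Me^{-4u_j^0}d\mu_{u_j}\geq F(u_j)-C\e_j\|u_j^0\| .
$$
We estimate the left-hand side by (\ref{up}), using that $u_j^-$ is bounded in $L^\infty$, and we estimate $\|u_j^0\|$ by (\ref{low}). Together with (\ref{en}) this gives
$$
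(1-C\e_j)F(u_j)\leq\frac1\alpha\cP(u_j^+,u_j^+)+C\leq\frac\kappa\alpha F(u_j)+C .
$$
Hence $F(u_j)$ is bounded above. Then $u_j^+$ is bounded by (\ref{en}), and $u_j^0$ is bounded by (\ref{low}).

In both cases a subsequence converges weakly in $\cH$. Along it, $u_j^-$ and $u_j^0$ converge, and the densities of $\mu_{u_j}$ converge in $L^2$ by Proposition \ref{p:mt}. By (\ref{dJ}), the functionals $\cP(u_j^+,\cdot)$ converge in the dual of $V_+$. So $u_j^+$ converges strongly.
\end{pf}

\begin{pfn} of Theorem \ref{t:presc}.\\
We apply Proposition \ref{p:saddle}. If $\kappa<0$, take $V=V_-$ and $X=V_0\oplus V_+$. Then $J$ is bounded below on $X$ by (\ref{low}). On $V$, the form $\cP$ is negative definite and $F$ grows at most linearly, so $J\to-\infty$.

If $\kappa>0$, take $V=V_-\oplus V_0$ and $X=V_+$. Then $J$ is bounded below on $X$ by (\ref{up}) with $\alpha>\kappa$. On $V$ we have $J\leq-\kappa F\to-\infty$ by (\ref{low}).

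In both cases $J$ has a critical point.
\end{pfn}

\begin{pfn} of Theorem \ref{t:crit}.\\
Sufficiency is Theorem \ref{t:presc}. Conversely, suppose that a metric in the class has constant $Q$-curvature and $T=0$. In this metric, $\ell(w)$ is $\kappa$ times the average of $w$. The average of a non-constant function lies strictly between its extrema, and $\ell|_{\cN}$ is conformally invariant. Hence the class is balanced.
\end{pfn}

\section{Four manifolds with non-negative Yamabe invariant}

We now prove Theorem \ref{t:main}. It will follow from an inequality for the functions in the kernel.

\begin{thm}\label{t:ker}
If $Y\geq0$, then every non-constant $w\in\cN$ satisfies
$$
\kappa\max_Mw<\ell(w)<\kappa\min_Mw .
$$
In particular $[g]$ is balanced, and the kernel is trivial unless $\kappa<0$.
\end{thm}

Put $\psi=\max w-w$. This is a smooth non-negative element of $\cN$, and the first inequality reads $\ell(\psi)<0$. The second one is the first applied to $-w$. Note that $\n\psi=0$ at every zero of $\psi$, including zeros on the boundary, because $\dn\psi=0$. We fix such a zero $p$.

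If $Y=0$, let $\hat g$ be a scalar-flat conformal metric with totally geodesic boundary, and put $\hat M=M$. If $Y>0$, let $\hat g=G(\cdot,p)^2g$ on $\hat M=M\setminus\{p\}$. This metric is also scalar-flat with totally geodesic boundary.

\begin{lem}\label{l:ineq}
We have $\displaystyle\ell(\psi)\leq-\frac14\int_{\hat M}|Ric_{\hat g}|^2\psi\,dV_{\hat g}$.
\end{lem}
\begin{pf}
Since $\psi\in\cN$, the number $\ell(\psi)$ can be computed by Lemma \ref{l:ell} in any metric $g_u$. This settles the case $Y=0$.

Let $Y>0$. Choose smooth functions $\rho_\e\geq0$, supported in $B_\e(p)$, with $\int\rho_\e dV=1$ and $\rho_\e\leq C\e^{-4}$. Solve
$$
L\phi_\e=\rho_\e,\qquad\dn\phi_\e=0 .
$$
Then $\phi_\e>0$, and $\phi_\e\to G(\cdot,p)$ smoothly on compact subsets of $\hat M$. On $B_\e(p)$, by (\ref{green}) and the choice of $p$,
$$
\phi_\e\geq c\e^{-2},\qquad|\n\phi_\e|\leq C\e^{-3},\qquad\psi\leq C\e^2,\qquad|\n\psi|\leq C\e .
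$$
The metric $g_\e=\phi_\e^2g$ has scalar curvature $R_\e=\rho_\e\phi_\e^{-3}$. Therefore
\begin{eqnarray*}
\int_MR_\e\,\D_{g_\e}\psi\,dV_{g_\e}&=&\int_M\frac{\rho_\e}{\phi_\e}\Big(\D\psi+\frac{2\langle\n\phi_\e,\n\psi\rangle}{\phi_\e}\Big)dV=O(\e^2),\\
\int_MR_\e^2\,\psi\,dV_{g_\e}&=&\int_M\frac{\rho_\e^2}{\phi_\e^2}\,\psi\,dV=O(\e^2).
\end{eqnarray*}
Lemma \ref{l:ell} now gives
$$
\ell(\psi)=-\frac14\int_M|E_{g_\e}|^2\psi\,dV_{g_\e}+O(\e^2),
$$
and we conclude by Fatou's lemma.
\end{pf}

\begin{pfn} of Theorem \ref{t:ker}.\\
Suppose $\ell(\psi)\geq0$. By Lemma \ref{l:ineq}, $Ric_{\hat g}$ vanishes wherever $\psi>0$. Since $\n\psi$ vanishes wherever $\psi=0$, we get $Ric_{\hat g}(\n\psi,\cdot)=0$ on all of $\hat M$. The equations $P^4\psi=0$ and $P^3\psi=0$ are conformally covariant, and in the metric $\hat g$ they reduce to
$$
\D_{\hat g}^2\psi=0\quad\mbox{in }\hat M,\qquad\dn\D_{\hat g}\psi=0\quad\mbox{on }\partial\hat M .
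$$
So $v=\D_{\hat g}\psi$ is harmonic with zero Neumann data.

If $Y=0$, then $v$ is constant with zero integral. Hence $v=0$, and $\psi$ is constant.

If $Y>0$, then by (\ref{green})
$$
v=G^{-2}\big(\D\psi+2G^{-1}\langle\n G,\n\psi\rangle\big)\to0\quad\mbox{at }p .
$$
The strong maximum principle and Hopf's lemma give $v=0$. The same argument applied to $\psi$ gives $\psi=0$.

In both cases $w$ is constant, a contradiction. This proves the two inequalities. Together they force $\kappa<0$, and dividing them by $\kappa$ gives the balancing condition.
\end{pfn}

\begin{pfn} of Theorem \ref{t:main}.\\
By Lemma \ref{l:rigid}, either $[g]$ contains the round metric of the sphere or hemisphere, which has the required properties, or $\kappa<\kappa_*$. In the second case we apply Theorems \ref{t:ker} and \ref{t:crit}.
\end{pfn}

\section{Principal eigenvalue of $P^{4,3}_g$ on conformally flat manifolds}

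In this section we prove Theorem \ref{t:lcf}. Until the last proof, $(M,g)$ is closed and locally conformally flat, with $R_g>0$.

By the theorem of Schoen and Yau \cite{sy} (see also \cite{cl}), $M=\Omega/\Pi$. Here $\Omega$ is a domain in $S^4=\R^4\cup\{\infty\}$ whose complement has Hausdorff dimension at most one, and $\Pi$ is a group of M\"obius transformations acting freely and properly discontinuously on $\Omega$. If $\Pi$ is trivial, then $M$ is conformal to the round sphere, where $P^4=\D(\D-2)$, and there is nothing to prove.

So we assume that $\Pi$ is non-trivial and that $\infty\in\Omega$. Let $\pi:\Omega\to M$ be the projection, and write $\pi^*g=\phi^2|dx|^2$. Then $\phi=O(|x|^{-2})$ at infinity, and $\phi(\gamma x)|\gamma'(x)|=\phi(x)$ for $\gamma\in\Pi$. We fix a compact set $D\subset\Omega\cap\R^4$ whose interior projects onto $M$.

The positivity of the scalar curvature is used through the following known fact.

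\begin{lem}\label{l:sum}
For $0\leq s<1$ we have $\int_\Omega\phi^{3-s}dx<\infty$. Moreover $\sum_\gamma\sup_D|\gamma'|<\infty$, where the sum omits finitely many elements of $\Pi$.
\end{lem}
\begin{pf}
The positive function $\phi$ satisfies $-6\D\phi=R\phi^3>0$. The set $S^4\setminus\Omega$ is polar, so $\phi$ extends to a superharmonic function on $\R^4$. Its Riesz mass is locally finite, and hence $\phi^3$ is locally integrable on $\R^4$. Together with the decay at infinity, this gives the first claim.

Next, $\int_{\gamma D}\phi^3dx=\int_D|\gamma'|\phi^3dx$, and the sets $\gamma D$ have bounded overlap. For all but finitely many $\gamma$ we have $|\gamma'(y)|=c_\gamma|y-\gamma^{-1}\infty|^{-2}$, and the point $\gamma^{-1}\infty$ stays at a fixed distance from $D$. Thus $\sup_D|\gamma'|\leq C\inf_D|\gamma'|$, and the second claim follows.
\end{pf}

For $0\leq s<1$ consider the matrix-valued kernels
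$$
k_s(z)=|z|^{-2-2s}\Big(I-2\,\frac{z\otimes z}{|z|^2}\Big),\qquad z\in\R^4 .
$$
For $s>0$ they are the kernels of the intertwining operators of the complementary series of the conformal group on vector fields \cite{do}. We only need their Fourier transform. From the identity
$$
k_s=\frac s{1+s}|z|^{-2-2s}I-\frac1{2s(1+s)}\n^2|z|^{-2s}
$$
and the Fourier transform of the Riesz kernels, we get
\begin{equation}\label{ft}
\widehat{k_s}(\xi)=\frac{2^{2-2s}\pi^2\,\Gamma(1-s)}{\Gamma(2+s)}\,|\xi|^{2s-2}\Big(sI+2(1-s)\frac{\xi\otimes\xi}{|\xi|^2}\Big).
\end{equation}
This matrix is positive definite for $0<s<1$.

The function $\varrho(x,y)=\phi(x)\phi(y)|x-y|^2$ does not depend on the choice of M\"obius coordinates. It is therefore smooth on $\Omega\times\Omega$ and invariant under the diagonal action of $\Pi$. So the double one-form
$$
k^g_s(x,y)=-\tfrac12\,\varrho^{-s}\,d_xd_y\log\varrho=\phi(x)^{-s}\phi(y)^{-s}k_s(x-y)
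$$
is symmetric and invariant. We define a symmetric operator $K_s$ on the one-forms of $M$ by
\begin{equation}\label{K}
\pi^*(K_s\omega)(x)=\int_\Omega k^g_s(x,y)\big(\tilde\omega(y)\big)\,dV_g(y)=\phi(x)^{-s}\big(k_s*(\phi^{4-s}\tilde\omega)\big)(x).
\end{equation}
Here $\tilde\omega$ is the vector field dual to $\pi^*\omega$ with respect to $\pi^*g$, extended by zero to $\R^4$. Its Euclidean length is $O(\phi^{-1})$. By Lemma \ref{l:sum}, $\phi^{4-s}\tilde\omega\in L^1(\R^4)$ for smooth $\omega$.

We will deduce Theorem \ref{t:lcf} from the following result.

\begin{thm}\label{t:K}
For $0\leq s<1$ and every smooth one-form $\omega$ on $M$, we have $\langle K_s\omega,\omega\rangle_{L^2}\geq0$.
\end{thm}

Let $\Lambda=(1+\n^*\n)^{1/2}$, acting on one-forms, and put
$$
A_s=(1-s)\,\Lambda^{1-s}K_s\Lambda^{1-s}.
$$

\begin{lem}[Ellipticity]\label{l:fam}
The operators $A_s$ extend to a norm-continuous family of bounded self-adjoint operators on $L^2$, for $0<s\leq1$. They are elliptic pseudodifferential operators of order zero, and $A_1=\frac{\pi^2}2\,{\rm Id}$.
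\end{lem}
\begin{pf}
We allow $s$ to be complex, with ${\rm Re}\,s\geq0$. On $D\times D$, the kernel of $K_s$ is the sum over $\gamma\in\Pi$ of the pull-backs
$$
k_s^g(x,\gamma y)\circ d\gamma(y)=\phi(x)^{-s}\phi(y)^{-s}\,|\gamma'(y)|^s\,k_s(x-\gamma y)\circ d\gamma(y).
$$
For all but finitely many $\gamma$, both $\gamma D$ and $\gamma^{-1}\infty$ stay at a fixed distance from $D$. The derivatives of $\gamma$ on $D$ are then $O(|\gamma'|)$, and those of $\log|\gamma'|$ are bounded. So each $C^m$ norm of the corresponding term is $O(\sup_D|\gamma'|)$, locally uniformly in $s$. By Lemma \ref{l:sum}, these terms add up to a smooth kernel which depends holomorphically on $s$.

It follows that the kernel of $K_s$ is smooth off the diagonal of $M\times M$. Near the diagonal, in a conformal chart, it differs from $k_s^g$ by a smooth kernel. The function $(1-s)\Gamma(1-s)$ is holomorphic near $s=1$. By (\ref{ft}), $(1-s)K_s$ is therefore a holomorphic family of pseudodifferential operators of order $2s-2$, for $s$ in a complex neighbourhood of $(0,1]$. Its principal symbol is $(1-s)\widehat{k_s}$, computed with the metric $g$, and this is positive definite for real $s\in(0,1]$. At $s=1$ the smooth remainder is multiplied by zero, and the operator equals $\frac{\pi^2}2{\rm Id}$.

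The powers $\Lambda^{1-s}$ form a holomorphic family of order $1-s$ \cite{se}. Hence $A_s$ has order zero, is locally uniformly bounded on $L^2$, and is weakly holomorphic in $s$. Such a family is continuous in norm.
\end{pf}

\begin{lem}[Injectivity]\label{l:inj}
For $0<s<1$ the operator $A_s$ is invertible.
\end{lem}
\begin{pf}
Since $A_s$ is elliptic and self-adjoint, it is enough to show that a smooth one-form $\omega$ with $K_s\omega=0$ vanishes. Put $Z=\phi^{4-s}\tilde\omega\in L^1(\R^4)$. By (\ref{K}), $k_s*Z=0$ on $\Omega\cap\R^4$, and hence almost everywhere on $\R^4$. For $0<s<1$ we have $k_s\in L^1+L^2$, so we may take Fourier transforms and obtain $\widehat{k_s}\widehat Z=0$. By (\ref{ft}), $Z=0$.
\end{pf}

\begin{pfn} of Theorem \ref{t:K}.\\
The family $A_s$, $0<s\leq1$, is a norm-continuous path of invertible self-adjoint operators, and $A_1$ is positive. Hence every $A_s$ is positive, which proves the claim for $0<s<1$. For fixed smooth $\omega$ we let $s\to0$. The kernels are dominated by $Cd(x,y)^{-3}$ for $s\leq\frac12$, so the inequality passes to the limit.
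\end{pfn}

The next lemma relates $K_0$ to the Paneitz operator.

\begin{lem}\label{l:link}
For every $u\in C^\infty(M)$ there is a smooth one-form $\omega$ such that
$$
K_0\omega=8\pi^2du,\qquad\langle K_0\omega,\omega\rangle_{L^2}=8\pi^2\,\cP(u,u).
$$
\end{lem}
\begin{pf}
Using a partition of unity, choose $v\in C^\infty_c(\Omega\cap\R^4)$ with $\sum_\gamma v\circ\gamma=u\circ\pi$. Let $X=-\n\D v$, computed in the Euclidean metric. Since $k_0(x-y)=-d_xd_y\log|x-y|$ and $\D^2(-\log|z|)=8\pi^2\delta_0$, we have $k_0*X=8\pi^2dv$.

Define $\omega$ by requiring
$$
\langle\omega,\eta\rangle_{L^2(M)}=\int_{\R^4}(\pi^*\eta)(X)\,dx
$$
for all one-forms $\eta$ on $M$. In other words, $\tilde\omega\,dV_g=\sum_\gamma\gamma_*(X\,dx)$. By the invariance of $k_0^g$,
$$
\pi^*(K_0\omega)=\sum_\gamma\gamma^*(k_0*X)=8\pi^2d(u\circ\pi).
$$
Finally, $\D^2(u\circ\pi)\,dx=\pi^*(P^4_gu\,dV_g)$ by conformal covariance. Hence
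$$
\langle\omega,du\rangle_{L^2}=\int_{\R^4}(u\circ\pi)\,\D^2v\,dx=\int_{\R^4}v\,\D^2(u\circ\pi)\,dx=\int_MuP^4_gu\,dV .
$$
\end{pf}

\begin{pfn} of Theorem \ref{t:lcf}.\\
Suppose first that $M$ is closed. We choose a conformal metric with $R>0$. Theorem \ref{t:K} and Lemma \ref{l:link} give $\cP(u,u)\geq0$. If $u\in\cN$, then $\langle K_0\omega,\omega\rangle_{L^2}=0$. Since $K_0$ is non-negative, the Cauchy-Schwarz inequality gives $K_0\omega=0$, that is, $du=0$.

Now let $\bM\neq\emptyset$. In conformal charts an umbilic hypersurface is a piece of a sphere. So the double of $M$ carries a smooth locally conformally flat structure for which the reflection is conformal. Choose a smooth reflection-invariant metric in this class. It restricts to a conformal metric on $M$ with totally geodesic boundary. The first eigenfunction of its conformal Laplacian is even, so it restricts to the first Neumann eigenfunction on $M$. Thus the double has positive Yamabe invariant. The even extension of $u\in\cH$ belongs to $H^2$ and has energy $2\cP(u,u)$, and the closed case applies.

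For uniqueness, let $\kappa=4\pi^2\chi(M)\leq0$. Suppose that $g$ and $g_u$ have unit volume, constant $Q$-curvature and zero $T$-curvature. By (\ref{law}),
$$
0\leq\cP(u,u)=2\kappa\int_Mu\,(e^{4u}-1)\,dV\leq0 .
$$
Hence $u$ is constant, and the volume normalization gives $u=0$.
\end{pfn}

\section{Examples}

We prove the two parts of Theorem \ref{t:ex} separately.

\begin{pfn} of Theorem \ref{t:ex} (i).\\
Let $\sigma_1,\sigma_2,\sigma_3$ be a left-invariant orthonormal coframe of the unit sphere $S^3$. The Berger metrics
$$
h_\tau=e^{4\tau}\sigma_1^2+e^{-2\tau}(\sigma_2^2+\sigma_3^2),\qquad\tau\geq0,
$$
all have the same volume form. Their scalar curvature $S(\tau)=8e^{2\tau}-2e^{8\tau}$ decreases from $6$ to $-\infty$, with $S'<0$ for $\tau>0$. The metric $dt^2+h_{\tau(t)}$ on $\R\times S^3$ has
$$
R=S(\tau)-6\dot\tau^2,\qquad Ric(\partial_t,\partial_t)=-6\dot\tau^2 .
$$
So, for functions of $t$ alone,
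\begin{equation}\label{1d}
\cP(u,u)=2\pi^2\int\Big(\ddot u^2+\big(\tfrac23S(\tau)+8\dot\tau^2\big)\dot u^2\Big)dt .
\end{equation}

Choose a smooth function $r$ on $\R$ with $-1\leq r\leq N$, such that $r=-1$ on $[-\frac52,\frac52]$ and $r(x)=N$ for $|x|\geq3$. The first Dirichlet eigenvalue of $-6\partial_x^2-1$ on $[-3,3]$ is $\frac{\pi^2}6-1>\frac12$. We can therefore fix $N$ so large that
\begin{equation}\label{well}
\int_I(6y'^2+ry^2)\,dx\geq\frac12\int_Iy^2dx
\end{equation}
for every interval $I\supset[-4,4]$ and every $y\in H^1(I)$.

For small $\e$, define $\tau$ on $|t|\leq4/\e$ by $S(\tau(t))=\e^2r(\e t)$. Extend it to a smooth compactly supported function which decreases with $|t|$ outside this interval, in such a way that $|\dot\tau|\leq C\e^3$ everywhere. For $\lambda\in[0,1]$, the scalar curvature of $g_\lambda=dt^2+h_{\lambda\tau(t)}$ is at least $\e^2r(\e t)-C\e^6$. By (\ref{well}), for $\e$ small,
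\begin{equation}\label{pos}
\int(6|\n\varphi|^2+R\varphi^2)\,dV_{g_\lambda}\geq\frac{\e^2}4\int\varphi^2dV_{g_\lambda}
\end{equation}
for all smooth $\varphi$ which vanish for large $|t|$. This holds on $\R\times S^3$, and also on $\{t\leq t_1\}$ if $t_1$ lies to the right of the support of $\tau$.

The metrics $\cosh^{-2}(t-t_1)\,g_\lambda$ extend smoothly to $S^4$, and $\{t\leq t_1\}$ becomes a hemisphere with totally geodesic boundary. Points have zero capacity, so (\ref{pos}) implies $Y>0$ on both manifolds and for every $\lambda$.

Since $\frac{\pi^2}{25}<\frac23$, there is $y\in C_c^\infty(-\frac52,\frac52)$ with $\int y'^2<\frac23\int y^2$. Let $\dot u(t)=y(\e t)$. Then $u$ is constant near the poles and near $t=t_1$, and (\ref{1d}) gives $\cP(u,u)<0$ for $\lambda=1$. So the lowest eigenvalue of $P^{4,3}$ on functions of mean zero is negative at $\lambda=1$. At $\lambda=0$ the metric is round, and this eigenvalue is positive. By continuity it vanishes for some $\lambda\in(0,1)$.
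\end{pfn}

\begin{pfn} of Theorem \ref{t:ex} (ii).\\
Consider the product of a surface $\Sigma$ of curvature $K$ with a surface $\Sigma'$ of constant curvature $-a$. For functions on $\Sigma$ we have
\begin{equation}\label{prod}
P^4u=\D^2u+{\rm div}\Big(\big(\tfrac23K+\tfrac43a\big)\n u\Big),\qquad Q=-\tfrac16\big(\D K+K^2+4aK+a^2\big).
\end{equation}
In what follows, $\ell$ and $\kappa$ are divided by the area of $\Sigma'$.

Let $(\Sigma,h)$ be a hyperbolic surface of genus two, of area $A$, with a short separating geodesic. Then $\lambda_1<\frac14$. Since $\lambda_2>\frac14$ by \cite{or}, the eigenvalue $\lambda_1$ is simple. Let $w$ be a corresponding eigenfunction, and set
$$
a=\tfrac12+\tfrac34\lambda_1,\qquad q=-\tfrac16(1-4a+a^2)>0 .
$$
Choose a smooth function $b$, supported in a coordinate disc contained in $\{w>\frac34\max w\}$, with $\int b^2dA=24\,qA$. With $x_1$ a coordinate on this disc, put
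$$
h_j=e^{2\varphi_j}h,\qquad\varphi_j=j^{-2}\,b\,|dx_1|_h^{-2}\cos(jx_1).
$$
Then $\varphi_j\to0$ uniformly, and $h_j$ has curvature $K_j=-1+b\cos(jx_1)+O(1/j)$. In particular $K_j\to-1$ and $K_j^2\to1+\frac12b^2$ in the weak-$*$ topology of $L^\infty$.

Define $a_j$ by
$$
\tfrac43a_j=\min_{u\not\equiv{\rm const}}\frac{\int_\Sigma\big(e^{-2\varphi_j}(\D_hu)^2-\frac23K_j|du|_h^2\big)dA}{\int_\Sigma|du|_h^2\,dA},
$$
and let $w_j$ be a minimizer with $\int w_j\,dA=0$ and $\int|dw_j|^2dA=\int|dw|^2dA$. The $w_j$ are bounded in $H^2$. Since $H^2$ embeds compactly in $H^1$, any weak limit minimizes the limiting quotient, whose minimum is $\lambda_1+\frac23$. Thus $a_j\to a$, and $w_j\rightharpoonup w$ after changing signs. The convergence of the minima gives $\|\D_hw_j\|_{L^2}\to\|\D_hw\|_{L^2}$. So $w_j\to w$ strongly in $H^2(\Sigma)$, and hence uniformly.

Let $g_j$ be the product of $h_j$ with a metric of curvature $-a_j$ on a surface $\Sigma'$ of genus two. By (\ref{prod}), the Euler-Lagrange equation of $w_j$ is $P^4_{g_j}w_j=0$. Also by (\ref{prod}), after integrating the term $\D K_j$ by parts,
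$$
\kappa_{g_j}\to qA-\frac1{12}\int_\Sigma b^2dA=-qA,\qquad
\ell_{g_j}(w_j)\to-\frac1{12}\int_\Sigma b^2w\,dA<-\frac32\,qA\max w .
$$
For large $j$ we therefore have $\kappa_{g_j}<0$ and $\ell_{g_j}(w_j)/\kappa_{g_j}>\max w_j$. The class $[g_j]$ is not balanced. By Theorem \ref{t:crit} it contains no metric of constant $Q$-curvature, and by Theorem \ref{t:main} its Yamabe invariant is negative.
\end{pfn}

\end{document}
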